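# Kinetic Fokker–Planck equations without confinement: two-sided Gaussian bounds, quenched homogenization and the Einstein relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the kinetic Fokker–Planck equation on the whole space, with an arbitrary bounded Lipschitz potential and an arbitrary uniformly elliptic friction matrix. We prove matching upper and lower Gaussian bounds on its fundamental solution for all times $t\ge1$, all positions and all velocities. The constants do not depend on the regularity of the friction. A large-scale Hölder estimate and a Liouville theorem follow. For Langevin dynamics in a stationary ergodic medium we deduce a quenched invariance principle and a quenched local limit theorem. Under finite range of dependence we prove that a small constant force produces a deterministic asymptotic velocity, and that this velocity satisfies the Einstein relation.

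## 1. Introduction

We study, for $z=(x,v)\in\mathbb R^d\times\mathbb R^d$, the equation
$$
\partial_tf+v\cdot\nabla_xf-\nabla U(x)\cdot\nabla_vf=\operatorname{div}_v\big(a(t,x,v)(\nabla_vf+vf)\big),\tag{1}
$$
where $a$ is a symmetric matrix and
$$
|U|+|\nabla U|\le\Lambda,\qquad \Lambda^{-1}\mathrm{Id}\le a\le\Lambda\,\mathrm{Id}.\tag{H}
$$
We assume that $U$ and $a$ are smooth with bounded derivatives. As in Nash's paper [N], this assumption is only qualitative. The constants in Theorem 1 do not depend on it, so the estimates pass to limits of smooth approximations of measurable $a$ and Lipschitz $U$.

Let $\gamma$ be the standard Gaussian density and $\mu=e^{-U(x)}\gamma(v)\,dx\,dv$. There is no confinement: $\mu$ has infinite mass. Put
$$
T=v\cdot\nabla_x-\nabla U\cdot\nabla_v,\qquad Lh=\operatorname{div}_v(a\nabla_vh)-av\cdot\nabla_vh .
$$
Then $h=f/(e^{-U}\gamma)$ solves
$$
\partial_th+Th=Lh.\tag{2}
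$$
Equation (1) is the forward equation of the Langevin process $Z_t=(X_t,V_t)$ with generator $T+L$. We write its transition probability from $(s,z')$ as $k(t,z;s,z')\,\mu(dz)$.

### Previous results

For $U=0$ and constant $a$, Bouin, Dolbeault, Mischler, Mouhot and Schmeiser [BDMMS] proved that $L^2$ norms decay at the rate of the heat equation. One of their proofs combines hypocoercivity with Nash's inequality, and they point out that it allows $x$-dependent coefficients. This is the kinetic version of the first step of [N]. In the parabolic theory the next steps are the two-sided Gaussian bounds and Hölder continuity [N, Ar, FS].

For kinetic equations with rough coefficients, the local Harnack inequality is known [GIMV]. So are two-sided bounds in the Kolmogorov scaling [LPP, AIN, DN]; see also [Au] for unbounded lower-order terms. In the presence of friction, that scaling describes only short times. For large times Gaddy [G1] gives a Gaussian upper bound. It is stated without dependence on the velocities, whereas the example after Theorem 1 shows that a bound valid for all velocities must depend on them. We do not use [G1]. We know of no large-time lower bound under (H).

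For periodic media, homogenization is proved in [HP, G2], large-scale regularity in [G2], and the Einstein relation in [Ro]. For random potentials, Papanicolaou and Varadhan [PV] proved the central limit theorem in a sense averaged over the medium. Lebowitz and Rost [LR] proved a weak Einstein relation, in which a force $F$ acts only for a time of order $|F|^{-2}$.

The full Einstein relation takes $t\to\infty$ before $F\to0$. For *overdamped* diffusions, which are elliptic and reversible, it was proved under finite range of dependence by Gantert, Mathieu and Piatnitski [GMP], using Shen's law of large numbers [S]. It was recently quantified by Bou-Rabee and Xu [BX]. To our knowledge, the almost sure limit theorems and the full Einstein relation were open for Langevin dynamics in random media.

### New results

**Theorem 1 (Gaussian bounds and Hölder estimate).** *There are $C$ and $\alpha>0$, depending only on $d$ and $\Lambda$, such that for all $z,z'$ and $\tau=t-s\ge1$,*
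$$
\frac{1}{C\tau^{d/2}}\,e^{-C\frac{|x-x'|^2}{\tau}-C\frac{|v|^2+|v'|^2}{\tau}}\le k(t,z;s,z')\le\frac{C}{\tau^{d/2}}\,e^{-\frac{|x-x'|^2}{C\tau}+C\frac{|v|^2+|v'|^2}{\tau}}.\tag{3}
$$
*Let $\mathsf B_r\subset\mathbb R^{2d}$ be the ball of radius $r$ about a point $(x_0,0)$. Every bounded solution of (2) on $[t_0-R^2,t_0]\times\mathbb R^{2d}$ satisfies*
$$
\operatorname*{osc}_{[t_0-r^2,t_0]\times\mathsf B_r}h\le C(r/R)^\alpha\|h\|_\infty\qquad(1\le r\le R).\tag{4}
$$
*In particular, bounded ancient solutions are constant.*

The velocity terms in (3) have the right order. Take $U=0$, $a=\mathrm{Id}$, $v=0$ and $|v'|\le e^\tau$. The explicit kernel is then comparable to
$$
\tau^{-d/2}\exp\big(-|x-x'-\theta v'|^2/(4\tau-8\theta)\big),\qquad\theta=\tanh(\tau/2).
$$
Choosing $x-x'=\theta v'$ and $x=x'$ shows that the term $|v'|^2/\tau$ is needed on both sides.

Now let $\omega=(U,a)$ be independent of time and random. We assume that its law $\mathbb P$ is stationary and ergodic under translations of $x$, and that (H) holds almost surely. Put $m=\mathbb E\,e^{-U(0)}$. We write $\mathbf P_z$ and $\mathbf E_z$ for the process started at $z$ in a fixed medium.

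**Theorem 2 (quenched limit theorems).** *There is a deterministic matrix $D$ whose symmetric part $D^s$ is positive definite, with the following properties. Let $g_t$ be the centred Gaussian density with covariance $2tD^s$. For almost every $\omega$:*

1. *For every $z$, the process $(X_{R^2t}/R)_{t\ge0}$ converges in law under $\mathbf P_z$, as $R\to\infty$, to Brownian motion with covariance $2D^s$.*
2. *For every $K$, $\ t^{d/2}|k(t,z;0,z')-m^{-1}g_t(x-x')|\to0$ as $t\to\infty$, uniformly in $x\in\mathbb R^d$, $|x'|\le K\sqrt t$ and $|v|,|v'|\le K$.*
3. *For every $f_0\in L^1(\mathbb R^{2d})$, the solution of (1) satisfies $\big\|f(t)-m^{-1}(\int f_0)\,g_t\,e^{-U}\gamma\big\|_{L^1}\to0$.*

*If $a$ is even in $v$, in particular if $a=a(x)$, then $D=D^s$.*

Let $\mathbf P^F_z$ be the law of the process with an additional constant force $F$. Its generator is $T+L+F\cdot\nabla_v$.

**Theorem 3 (Einstein relation).** *Assume also that, for some $r_0$, the restrictions of $\omega$ to any two sets of positions at distance greater than $r_0$ are independent. For $0<|F|\le1$ there is a deterministic vector $\ell(F)\ne0$ such that, for almost every $\omega$ and every $z$, we have $X_t/t\to\ell(F)$ $\mathbf P_z^F$-almost surely. Moreover,*
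$$
\ell(F)=DF+o(|F|)\qquad\text{as }F\to0 .
$$

Thus mobility equals diffusivity, in every dimension, for the dynamics
$$
dX=V\,dt,\qquad dV=\big(F-\nabla U(X)-a(X)V\big)dt+\sqrt{2a(X)}\,dW.
$$

### Method

Two obstacles prevent a direct use of Nash's argument.

First, the evolution does not in general map $L^1(\mu)$ to $L^\infty$. We prove a small gain of integrability and iterate it only up to an exponent $p\approx t$. This produces the factor $e^{C|v|^2/t}$.

Second, the dissipation of $\log h$ controls no spatial derivative. We recover the spatial gradient up to an error that is merely integrable. Nash's Riccati inequality is then replaced by a weaker one, of the form $G'\lesssim-\min(G^2/R^2,G/R)$, which still suffices.

The proof of Theorem 3 uses no regeneration times.

## 2. Preliminaries

In Sections 2–4, the constants $C,c>0$ depend only on $d$ and $\Lambda$. We write $\|\cdot\|_p$ for the norm of $L^p(\mu)$ and $\langle h\rangle=\int h\gamma\,dv$. The operator $T$ is antisymmetric in $L^2(\mu)$, and
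$$
\langle gLh\rangle=-\langle a\nabla_vg\cdot\nabla_vh\rangle,\qquad\langle vh\rangle=\langle\nabla_vh\rangle,\qquad\langle(h-\langle h\rangle)^2\rangle\le\langle|\nabla_vh|^2\rangle .
$$

The kernel $k$ is smooth by Hörmander's theorem. It is a probability density for $\mu$ in each of $z$ and $z'$. We write $P_t$ for the solution operator of (2) over any time interval of length $t$. It is positive and contracts every $L^p(\mu)$.

**Duality.** The function $k(-s,(x',-v');-t,(x,-v))$ is the kernel for the matrix $a(-t,x,-v)$. Hence every estimate proved under (H) also holds with the two endpoints exchanged.

For data in $C_c^\infty$, the solution is smooth and bounded. It is also integrable against $e^{A|x|+|v|^2/4}\mu$ for every $A$, locally uniformly in time, because $e^{3|v|^2/8}$ is a Lyapunov function. Cutoffs therefore justify the energy identities of Section 3, and the resulting bounds extend by density.

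**Local estimates.** Set
$$
Q_r(t_0,x_0,v_0)=\{-r^2<t-t_0\le0,\ |x-x_0-(t-t_0)v_0|<r^3,\ |v-v_0|<r\}.
$$
Equation (2) has the form $(\partial_t+v\cdot\nabla_x)h=\operatorname{div}_v(a\nabla_vh)+b\cdot\nabla_vh$ with $|b|\le\Lambda(1+|v|)$. If $r\le1/(2+2|v_0|)$, then $r|b|\le\Lambda$ on $Q_r(t_0,z_0)$. After rescaling, [GIMV, Theorems 12 and 4 of the arXiv version] give the following. There are $\vartheta,\varsigma\in(0,1)$, depending only on $d$ and $\Lambda$, such that every nonnegative solution on $Q_r(t_0,z_0)$ satisfies
$$
h(t_0,z_0)^2\le Cr^{-4d-2}\int_{Q_r(t_0,z_0)}h^2\,dt\,dx\,dv,\tag{5}
$$
$$
\sup_{Q_{\vartheta r}(t_0-\varsigma r^2,\ x_0-\varsigma r^2v_0,\ v_0)}h\le Ch(t_0,z_0).\tag{6}
$$

## 3. The upper bound

Following Davies [Da], put $P_t^\xi h=e^{\xi\cdot x}P_t(e^{-\xi\cdot x}h)$ for $\xi\in\mathbb R^d$. By positivity it suffices to consider $h\ge0$.

**Lemma 4.** *There is $\delta=\delta(d,\Lambda)>0$ such that:*

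- (a) $\|P_t^\xi\|_{2\to2}\le e^{\Lambda|\xi|^2t}$;
- (b) $P^\xi_th(z)\le Ce^{C|\xi|^2t+|v|^2}\|h\|_2$ *for* $t\ge1/4$;
- (c) $\|P_1\|_{2\to2+2\delta}\le C$.

*Proof.* (a) The function $g=P_t^\xi h$ solves $\partial_tg+Tg=Lg+(\xi\cdot v)g$. Therefore
$$
\tfrac12\tfrac d{dt}\|g\|_2^2=\int(-a\nabla_vg\cdot\nabla_vg+2g\,\xi\cdot\nabla_vg)\,d\mu\le\Lambda|\xi|^2\|g\|_2^2 .
$$

(b) Apply (5) at $(t,z)$ with $r=1/(4+4|v|)$. On this cylinder the position stays within distance $1$ of $x$, and the Gaussian density is comparable to $\gamma(v)$. By (a),
$$
P_t^\xi h(z)^2\le C(1+|v|)^{4d}e^{|v|^2/2}e^{2|\xi|+2\Lambda|\xi|^2t}\|h\|_2^2 .
$$

(c) For $g=e^{\delta t|v|^2}P_th$ and $0\le t\le1$,
$$
\tfrac12\tfrac d{dt}\|g\|_2^2=-\int a\nabla_vg\cdot\nabla_vg\,d\mu+\int\big(\delta|v|^2-2\delta t\,\nabla U\cdot v+4\delta^2t^2\,av\cdot v\big)g^2d\mu .
$$
Gaussian integration by parts gives $\langle|v|^2g^2\rangle\le2d\langle g^2\rangle+4\langle|\nabla_vg|^2\rangle$. For small $\delta$ the right side above is thus at most $C\|g\|_2^2$. Hence $\|e^{\delta|v|^2}P_1h\|_2\le C\|h\|_2$. Combining this with (b),
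$$
\int(P_1h)^{2+2\delta}d\mu\le C\|h\|_2^{2\delta}\int(P_1h)^2e^{2\delta|v|^2}d\mu\le C\|h\|_2^{2+2\delta}.\qquad\square
$$

Define $\kappa>1$ and $\beta>0$ by
$$
\frac1\kappa=\frac12+\frac1{2+2\delta},\qquad\beta=d\Big(1-\frac1\kappa\Big).
$$
Let $P_{t,F}$ be the solution operator of (2) with $U$ replaced by $U-F\cdot x$, and let $\mu_F=e^{F\cdot x}\mu$. The next proof uses a variant of the modified norm of [DMS, BDMMS].

**Lemma 5.**

- (a) $\|P_t\|_{2\to2+2\delta}\le Ct^{-\beta/2}$ *for* $t\ge1$.
- (b) *For $|F|\le1$ and $t\ge0$, the norm of $P_{t,F}$ on $L^2(\mu_F)$ is at most $Ce^{-c|F|^2t}$.*

*Proof.* Let $g=e^{F\cdot x/2}P_{t,F}h$ and $\mathsf D=\nabla_x-F/2$. Then
$$
\partial_tg+v\cdot\mathsf Dg=(\nabla U-F)\cdot\nabla_vg+Lg,\qquad\tfrac d{dt}\|g\|_2^2\le-c\|\nabla_vg\|_2^2 .
$$
The moments $\rho=\langle g\rangle$, $j=\langle vg\rangle$ and $S=\langle v\otimes\nabla_vg\rangle$ satisfy
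$$
\partial_t\rho+\mathsf D\cdot j=(\nabla U-F)\cdot j,\qquad\partial_tj+\mathsf D\rho+\mathsf D\cdot S=B,
$$
where $B=\langle v\,(\nabla U-F)\cdot\nabla_vg\rangle-\langle a\nabla_vg\rangle$. The $L^2(dx)$ norms of $j$, $S$ and $B$ are at most $C\|\nabla_vg\|_2$.

The Fourier symbol of $\mathsf D$ is $\mathsf m(\eta)=i\eta-F/2$, and $|\mathsf m|^2=|\eta|^2+|F|^2/4$. Set
$$
J=\operatorname{Re}\int\frac{\hat\jmath\cdot\overline{\mathsf m\hat\rho}}{1+|\mathsf m|^2}\,d\eta,\qquad N^2=\int\frac{|\mathsf m|^2|\hat\rho|^2}{1+|\mathsf m|^2}\,d\eta .
$$
In $J'$, the term containing $\partial_tj$ is at most $-N^2+CN\|\nabla_vg\|_2$. The term containing $\partial_t\rho$ is at most $C\|\nabla_vg\|_2^2$. For a small $\varepsilon>0$, the quantity $H=\|g\|_2^2+\varepsilon J$ is therefore comparable to $\|g\|_2^2$, and
$$
H'\le-c\big(\|\nabla_vg\|_2^2+N^2\big),\qquad H\le C\big(\|\nabla_vg\|_2^2+\|\rho\|_2^2\big).\tag{7}
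$$
Since $N^2\ge c|F|^2\|\rho\|_2^2$, this proves (b).

For (a), take $F=0$. Let $q$ be conjugate to $2+2\delta$, and let $\|h\|_q=1$. Splitting frequencies at $1/R\le1$ and using the Hausdorff–Young inequality gives $\|\rho\|_2^2\le CR^{-2\beta}+CR^2N^2$. By (7),
$$
H\le CR^{-2\beta}-CR^2H'\qquad\text{for all }R\ge1 .
$$
The dual of Lemma 4(c) gives $H\le C$ for $t\ge1$. We may therefore choose $R=(C'/H)^{1/(2\beta)}$ with $C'$ large. This gives $H'\le-cH^{1+1/\beta}$, so $H\le Ct^{-\beta}$. Duality yields (a). $\square$

**Proposition 6.** *For $t\ge1/4$ and $\xi\in\mathbb R^d$,*
$$
\Big(\int e^{2\xi\cdot(x-x')}k(t,z;0,z')^2\mu(dz)\Big)^{1/2}\le Ct^{-d/4}e^{C|\xi|^2t+C|v'|^2/t},\tag{8}
$$
$$
\int e^{c|x-x'|^2/t+c|v|^2}k(t,z;0,z')\,\mu(dz)\le Ce^{C|v'|^2/t}.\tag{9}
$$

*Proof.* The Cauchy–Schwarz inequality gives $(P_t^\xi h)^2\le P_t^{2\xi}h\cdot P_th$. By Hölder's inequality and Lemmas 4(a) and 5(a),
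$$
\|P_t^\xi\|_{2\to2\kappa}\le Ct^{-\beta/4}e^{C|\xi|^2t}\qquad(t\ge1).
$$
For $p\ge2$, Jensen's inequality gives $(P_t^\xi h)^{p/2}\le P_t^{p\xi/2}(h^{p/2})$. Applying this to the last bound and to Lemma 4(b), we obtain
$$
\|P_t^\xi\|_{p\to\kappa p}\le C^{1/p}\,t^{-\frac d2(\frac1p-\frac1{\kappa p})}e^{Cp|\xi|^2t}\quad(t\ge1),\qquad P_1^\xi h(z)\le Ce^{Cp|\xi|^2+2|v|^2/p}\|h\|_p.\tag{10}
$$

Let $t$ be large. Put $p_i=2\kappa^i$, and let $n$ be the first index with $p_n\ge t$. For $0\le i<n$ put
$$
t_i=1+\tfrac12(1-\kappa^{-2})\kappa^{-2i}\,t .
$$
Since $n\le C\log t$, we have $\sum t_i\le t-1$. Also $\sum p_it_i\le Ct$.

Apply Lemma 4(a) for a time $t-1-\sum t_i$. Then apply the first bound in (10) with $(p_i,t_i)$ for each $i<n$. Finally apply the second bound with $p=p_n\in[t,\kappa t]$. Because $\sum(1+i)/p_i<\infty$ and $t^{1/p_n}\le2$, the result is
$$
P_t^\xi h(z)\le Ct^{-d/4}e^{C|\xi|^2t+C|v|^2/t}\|h\|_2 .
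$$
For bounded $t\ge1/4$, this inequality is Lemma 4(b). It is the dual form of (8).

Now multiply the square of (8) by $t^{d/2}e^{-C'|\xi|^2t}$, with $C'$ large, and integrate in $\xi$. This gives
$$
\int e^{|x-x'|^2/(C't)}k^2\,\mu(dz)\le Ct^{-d/2}e^{C|v'|^2/t}.
$$
The Cauchy–Schwarz inequality yields (9). $\square$

**Proof of the upper bound in (3).** Use the Chapman–Kolmogorov identity at the middle time, together with (8) and its dual. We get
$$
e^{\xi\cdot(x-x')}k(t,z;s,z')\le C\tau^{-d/2}e^{C|\xi|^2\tau+C(|v|^2+|v'|^2)/\tau}.
$$
Take $\xi=(x-x')/(2C\tau)$. $\square$

We record a consequence of (9). Starting from $z'$, for each $t\ge1/4$, with probability at least $1/2$,
$$
|X_t-x'|^2\le C(t+|v'|^2)\quad\text{and}\quad|V_t|^2\le C(1+|v'|^2/t).\tag{11}
$$

## 4. The lower bound and the Hölder estimate

**Lemma 7.** *For $1\le t\le t_*$, with $C_*=C_*(d,\Lambda,t_*)$,*
$$
k(t,z;0,z')\ge\exp\big(-C_*(1+|x-x'|^2+|v|^2+|v'|^2)\big).
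$$

*Proof.* By (11) there is a point $z_1$ with $|x_1-x'|+|v_1|\le C(1+|v'|)$ and $k(\frac12,z_1;0,z')\ge c(1+|v'|)^{-d}$. Let $y$ be the cubic polynomial such that $(y,\dot y)$ equals $z_1$ at time $1/2$ and $z$ at time $t$. On $[\frac12,t]$ we have
$$
1+|\dot y|+|\ddot y|\le A:=C_*(1+|x-x'|+|v|+|v'|).
$$

Divide $[\frac12,t]$ into at most $C_*A^2$ equal steps of length $\varsigma r^2$, with $Ar$ smaller than a suitable constant. Consecutive points of the subdivision satisfy
$$
|\dot y_{i-1}-\dot y_i|\le Ar^2<\vartheta r,\qquad|y_{i-1}-y_i+\varsigma r^2\dot y_i|\le Ar^4<(\vartheta r)^3 .
$$
So (6) applies to $k(\cdot,\cdot\,;0,z')$ at each step, and each step costs a factor $C$. $\square$

The next lemma is the large-scale kinetic version of Nash's $G$-bound. Let $\phi(x)=c_RR^{-d}e^{-\sum|x_i|/R}$, with $c_R$ chosen so that $\nu=\phi\mu$ is a probability measure. Note that $c\le c_R\le C$.

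**Lemma 8.** *There is $R_0=R_0(d,\Lambda)$ such that, for $R\ge R_0$, $|x'|\le R$ and $|v'|\le1$,*
$$
\int\log\big(R^dk(R^2,z;0,z')\big)\,\nu(dz)\ge-C .
$$

*Proof.* Put $h=R^dk(\cdot,\cdot\,;0,z')$ and $w=\log h$. Then
$$
\partial_tw+Tw=Lw+a\nabla_vw\cdot\nabla_vw.\tag{12}
$$
By the upper bound, $\langle w\rangle\le C_1$ for $t\in[R^2/4,R^2]$. Define
$$
G(t)=C_1-\int w\,d\nu,\qquad\sigma(t,x)=\langle|\nabla_vw|^2\rangle,\qquad I_n=\int_n^{n+1}\!\!\int\sigma\,d\nu\,dt .
$$
We must show that $G(R^2)\le C$.

*Step 1: almost monotonicity.* On $[1,R^2]$ the function $w$ has at most quadratic growth in $z$, by Lemma 7 and the upper bound. Test (12) with $\phi\,\zeta(z/A)^2$, where $\zeta$ is a cutoff, and let $A\to\infty$. The last term of (12) absorbs the cutoff error that involves $\nabla_vw$. We find that $\sigma$ is integrable and that
$$
G'=-\int\nabla\phi\cdot\nabla_vw\,d\mu-\int a\nabla_vw\cdot\nabla_vw\,d\nu\le\frac C{R^2}-c\int\sigma\,d\nu.\tag{13}
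$$
Lemma 7 gives $G(1)\le CR^2$. Hence $G\le CR^2$ on $[1,R^2]$.

*Step 2: the spatial gradient.* Choose an odd field $b\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ with $\langle b\otimes v\rangle=\mathrm{Id}$. Multiply (12) by $b(v)$ and average in $v$. This gives
$$
\nabla_x\langle w\rangle=-\partial_t\langle bw\rangle-\operatorname{div}_x\langle(b\otimes v-\mathrm{Id})w\rangle+O(\sqrt\sigma+\sigma).
$$
The functions $b$ and $b\otimes v-\mathrm{Id}$ have mean zero. By the Gaussian Poincaré inequality, both averages on the right are therefore $O(\sqrt\sigma)$.

Fix a smooth probability density $\eta$ supported in $(0,1)\times B_1$. For integers $n\in[R^2/2,R^2-1]$, set
$$
u_n(x)=\iint\eta(t-n,x-y)\big(C_1-\langle w\rangle(t,y)\big)\,dy\,dt\ \ge0 .
$$
Move the derivatives onto $\eta$, and use that $\phi$ varies by a bounded factor on unit balls. We obtain
$$
\int|\nabla u_n|\,\phi\,dx\le C\big(\sqrt{I_n}+I_n\big).\tag{14}
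$$
Since $C_1-\langle w\rangle\ge0$, the same comparison of weights, together with (13), gives
$$
G(n+1)\le C+C\int u_n\phi\,dx.\tag{15}
$$

*Step 3: a set on which $u_n$ is bounded.* Let $M(x)$ be the integral of $h(n-1,\cdot)$ over $B_1(x)\times\{|v|\le C\}$ with respect to $\mu$. The upper bound gives $M\le C$, while (11) gives $\int_{B_{CR}}M\,dx\ge cR^d$. Thus $M\ge c$ on a set $E\subset B_{CR}$ with $|E|\ge cR^d$.

For $x\in E$, $y\in B_1(x)$ and $t\in[n,n+1]$, Lemma 7 gives $h(t,y,v)\ge ce^{-C|v|^2}$. Hence $u_n\le C$ on $E$.

The $L^1$ Poincaré inequality for the product exponential measure reads
$$
\int|u-\bar u|\,\phi\,dx\le CR\int|\nabla u|\,\phi\,dx,
$$
where $\bar u$ is the $\phi$-weighted mean. Since $\int_E\phi\,dx\ge c$, we deduce from (14) and (15) that
$$
G(n+1)\le C+CR\big(\sqrt{I_n}+I_n\big).
$$
By (13) there is therefore a constant $C_2$ such that, whenever $G(n+1)\ge C_2$,
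$$
G(n)-G(n+1)\ge c\min\Big(\frac{G(n+1)^2}{R^2},\frac{G(n+1)}R\Big).\tag{16}
$$

*Step 4: conclusion.* Suppose $G(\lfloor R^2\rfloor)\ge A\ge C_2$, and run (16) backwards in $n$. Passing from a level $y$ to the level $2y$ takes at most $C(R^2/y+R)$ steps. So $G$ exceeds the bound $CR^2$ of Step 1 within $CR^2/A+CR\log R$ steps. For $A$ and $R_0$ large, this number is less than $R^2/4$, which is a contradiction. Thus $G(\lfloor R^2\rfloor)\le C$, and (13) finishes the proof. $\square$

**Proof of the lower bound in (3).** We take $s=0$.

*Near the diagonal.* Let $|v|,|v'|\le1$, $|x|,|x'|\le R$ and $R\ge R_0$. Since $\mu\ge cR^d\nu$,
$$
k(2R^2,z;0,z')\ge cR^{-d}\int R^dk(2R^2,z;R^2,\cdot)\ R^dk(R^2,\cdot\,;0,z')\,d\nu\ge cR^{-d}.
$$
The last step uses Jensen's inequality, Lemma 8 and its dual. By translation, and by Lemma 7 for bounded times,
$$
k(t,z;0,z')\ge ct^{-d/2}\qquad\text{if }t\ge1,\ |x-x'|\le\sqrt t,\ |v|,|v'|\le1.\tag{17}
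$$

*All positions.* Keep $|v|,|v'|\le1$, and put $n=\lfloor16|x-x'|^2/t\rfloor+1$.

If $n\le t$, split $[0,t]$ into $n$ equal steps. Restrict the intermediate velocities to $B_1$. Restrict the intermediate positions to balls of radius $\frac14\sqrt{t/n}$, equally spaced along $[x',x]$. Then (17) gives $k\ge c^nt^{-d/2}$.

If $n>t$, use instead $\lfloor t\rfloor$ steps, unit balls and Lemma 7. This gives $k\ge\exp(-Ct-C|x-x'|^2/t)$, and here $t\le1+16|x-x'|^2/t$.

In both cases,
$$
k(t,z;0,z')\ge ct^{-d/2}e^{-C|x-x'|^2/t}\qquad(t\ge1,\ |v|,|v'|\le1).\tag{18}
$$

*All velocities.* By Lemma 7 we may assume $t\ge6$. Apply (11) at time $t/3-1$, and then Lemma 7 for one unit of time. The measure $k(t/3,\cdot\,;0,z')\mu$ then gives mass at least $\exp(-C-C|v'|^2/t)$ to the set
$$
\{(y,u):\ |y-x'|^2\le C(t+|v'|^2),\ |u|\le1\}.
$$
The dual statement holds for $k(t,z;2t/3,\cdot)\mu$. Using (18) on the middle third of $[0,t]$ gives (3). $\square$

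**Proof of (4).** Itô's formula for the dual process shows that bounded solutions are represented by $k$. For $r\ge1$, let $O(r)$ be the oscillation of $h$ on $[t_0-\min(r,R)^2,t_0]\times\mathsf B_r$.

Let $r\le R/2$. For $(t,z)\in[t_0-r^2,t_0]\times\mathsf B_r$, consider the probability measure $k(t,z;t_0-2r^2,\cdot)\mu$. By (3), all these measures dominate one fixed measure of mass $c_0>0$ carried by $\mathsf B_r$. By the dual of (9), each gives mass at most $Ce^{-cK^2}$ to the complement of $\mathsf B_{Kr}$, for every $K\ge2$. Therefore
$$
O(r)\le(1-c_0)\,O(Kr)+C\sum_{i\ge1}e^{-cK^{2i}}O(K^{i+1}r).
$$
Choose $K$ large, and then $\alpha\in(0,1)$ small, so that
$$
(1-c_0)K^\alpha+C\sum_{i\ge1}e^{-cK^{2i}}K^{i+1}<1 .
$$
Then the finite number $\sup_{r\ge1}r^{-\alpha}O(r)$ equals the supremum over $r>R/2$. The latter is at most $4R^{-\alpha}\|h\|_\infty$. This proves (4). Letting $R\to\infty$ gives the Liouville property, and Theorem 1 is proved. $\square$

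## 5. Quenched homogenization

By ergodicity, the supremum norms of the derivatives of $\omega$ are deterministic. From now on constants may depend on them.

Itô's formula gives, for $|F|\le1$ and all $t\ge0$,
$$
\mathbf E_z^F|V_t|^4\le C(1+|v|^4).\tag{19}
$$
Using (9) for $t\ge1$ and (19) for $t\le1$, we also have
$$
\mathbf E_z|X_t-x|^4\le C\big(t^2+\min(t,1)^2|v|^4\big).\tag{20}
$$

We use the ergodic theorem in its standard form [JKO]. If $A$ is a stationary field with $\mathbb E|A|^2<\infty$, then almost surely $A(R\,\cdot)\rightharpoonup\mathbb EA$ in $L^2_{\rm loc}$ as $R\to\infty$.

**Lemma 9 (correctors).** *For $1\le i\le d$ there is a random function $\chi_i=\theta_i(x)+\psi_i(x,v)$ such that almost surely $(T+L)\chi_i=-v_i$. The fields $\nabla\theta_i$ and $\psi_i$ are stationary, and*
$$
\mathbb E\nabla\theta_i=0,\qquad\mathbb E|\nabla\theta_i|^2+\mathbb E\langle\psi_i^2+|\nabla_v\psi_i|^2\rangle<\infty .
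$$

*Proof.* As in [PV], we start from the resolvent. For $0<\lambda\le1$ let
$$
u(z)=\int_0^\infty e^{-\lambda t}\,\mathbf E_z(V_t)_i\,dt .
$$
This field is stationary, is bounded by $C(1+|v|)/\lambda$, and solves $\lambda u-(T+L)u=v_i$. Test this equation with $u\phi$, where now $\phi=e^{-\varepsilon\sqrt\lambda|x|}$:
$$
\int(\lambda u^2+a\nabla_vu\cdot\nabla_vu)\,\phi\,d\mu=\int(\phi\,\partial_{v_i}u-u\,\nabla_vu\cdot\nabla\phi)\,d\mu .
$$
For small $\varepsilon$, Young's inequality bounds the left side by $C\int\phi\,dx$. Taking expectations and using stationarity,
$$
\lambda\,\mathbb E\langle u^2\rangle+\mathbb E\langle|\nabla_vu|^2\rangle\le C .
$$

Let $\rho=\langle u\rangle$. Multiply the equation by $v$ and average, as in Lemma 5. This gives $\nabla\rho=B-\operatorname{div}S$, where $B$ and $S$ are stationary and bounded in $L^2(\mathbb P)$ uniformly in $\lambda$.

Put $\theta^\lambda=(1-\Delta_x)^{-1}\rho$. Both $\nabla\theta^\lambda$ and $\rho-\theta^\lambda=-\Delta_x\theta^\lambda$ are obtained from $B$ and $S$ by bounded Fourier multipliers. By the spectral theorem for the translation group, they are bounded in $L^2(\mathbb P)$. Hence $\psi^\lambda=u-\theta^\lambda$ is bounded in $L^2(\mathbb P;H^1(\gamma))$.

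Take weak limits of $\psi^\lambda$ and $\nabla\theta^\lambda$ along a sequence $\lambda\to0$. Call the first limit $\psi_i$. The second is curl-free with mean zero, so it is the gradient of a function $\theta_i$. Since $\lambda u\to0$ in $L^2(\mathbb P\otimes\gamma)$, the equation passes to the limit in distributions. The solution is smooth by hypoellipticity. $\square$

Define
$$
D_{ij}=m^{-1}\,\mathbb E\big[e^{-U}\langle v_j\psi_i\rangle\big]=m^{-1}\,\mathbb E\big[e^{-U}\langle\partial_{v_j}\psi_i\rangle\big].\tag{21}
$$
The first expression will appear as the diffusivity and the second as the mobility. To see both, we add a slowly varying potential. Repeated indices are summed.

**Proposition 10.** *The matrix $D^s$ is positive definite, and the following holds for almost every $\omega$.*

*Let $R\to\infty$ along any sequence. Let $\Psi_R,\Psi\in C_b^\infty(\mathbb R^d)$ with $\Psi_R\to\Psi$ in $C_b^1$. Let $z_R=(x_R,v_R)$, with $x_R/R\to y_0$ and $v_R$ bounded. Consider the process with potential $U+\Psi_R(\cdot/R)$ started at $z_R$, and let $k^R$ be its kernel. Let $p(t,y)$ be the transition density from $y_0$ of the diffusion with generator*
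$$
\mathcal A=D_{ij}(\partial_i\partial_j-\partial_j\Psi\,\partial_i).
$$
*Then*
$$
h_R(t,y,v):=R^dk^R(R^2t,(Ry,v);0,z_R)\longrightarrow m^{-1}e^{\Psi(y)}p(t,y)
$$
*locally uniformly on $(0,\infty)\times\mathbb R^{2d}$. Moreover, $X_{R^2\cdot}/R$ converges in law to this diffusion.*

*Proof.* The new potentials satisfy (H) with a constant independent of $R$, so all previous estimates are uniform in $R$. We apply the ergodic theorem only to finitely many fields built from $U$ and the correctors. The exceptional set of media is therefore independent of the sequences.

*Compactness.* Fix $t_1>0$. Split $k^R(R^2t_1,\cdot\,;0,z_R)$ into its parts on $\{|v|\le R\}$ and on $\{|v|>R\}$. By (3), the first part is $O(R^{-d})$, so (4) applies to its evolution. Again by (3), the second part contributes $O(e^{-cR^2})$ to $h_R$ for $t\ge2t_1$ and bounded $v$.

Hence, along a subsequence, $h_R$ converges locally uniformly to a continuous function $h(t,y)$ that does not depend on $v$. By (3), $h$ has a Gaussian upper bound, and
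$$
\langle|h_R-h|^2\rangle\to0\quad\text{locally uniformly in }(t,y).\tag{22}
$$
The energy identity and (8) give, after rescaling,
$$
\int_{t_1}^\infty\!\!\int\langle|\nabla_vh_R|^2\rangle\,dy\,dt\le C(t_1)R^{-2}.\tag{23}
$$

*The limit equation.* Let $\varphi\in C_c^\infty(\mathbb R^d)$ be supported in a ball $B$. Subtract from $\theta_i$ a constant, depending on $R$, so that $\theta_i(R\,\cdot)$ has mean zero on $B$. The ergodic theorem and Rellich's theorem give
$$
R^{-1}\theta_i(R\,\cdot)\to0\quad\text{in }L^2(B).\tag{24}
$$
We use the oscillating test function $\Phi_R=\varphi(y)+R^{-1}\partial_i\varphi(y)\chi_i(Ry,v)$. Put $d\pi_R=e^{-U(Ry)-\Psi_R(y)}dy$. Since $(T+L)\chi_i=-v_i$,
$$
\Big[\int\langle h_R\Phi_R\rangle\,d\pi_R\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\Big(\langle h_Rv_j\chi_i\rangle\,\partial_i\partial_j\varphi-\langle h_R\,\partial_{v_j}\psi_i\rangle\,\partial_j\Psi_R\,\partial_i\varphi\Big)d\pi_R\,dt .
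$$

The contribution of $\theta_i$ to the right side involves $\langle h_Rv_j\theta_i\rangle=\theta_i\langle\partial_{v_j}h_R\rangle$. It tends to zero by (23) and (24). In the other terms, (22) allows us to replace $h_R$ by $h$. The ergodic theorem and (21) then show that $\tilde p=me^{-\Psi}h$ satisfies
$$
\Big[\int\tilde p\,\varphi\,dy\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\tilde p\,\mathcal A\varphi\,dy\,dt .
$$
By the Gaussian bound, $\tilde p(t)$ is a probability density that tends to $\delta_{y_0}$ as $t\to0$.

When $\Psi=0$, the equation shows that $\tilde p(t)$ has covariance $2tD^s$. Since $\tilde p(t)$ is a density, $D^s$ is positive definite. So $\mathcal A$ is uniformly elliptic with smooth bounded coefficients. Uniqueness for its forward equation gives $\tilde p=p$, and the whole sequence converges.

*Convergence of paths.* The sequence $z_R$ was arbitrary, so the kernels converge locally uniformly in both endpoints. Also $\pi_R\rightharpoonup me^{-\Psi}dy$. With the Markov property, this gives convergence of the finite-dimensional distributions. Finally, (19) and (20) give $\mathbf E|X_t-X_s|^4\le C|t-s|^2$ for all $s,t$, which implies tightness. $\square$

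**Proof of Theorem 2.** Take $\Psi_R=0$. Proposition 10 gives statement 1. With the upper bound in (3), it also gives statement 2.

By statement 2 and (3), for each $z'$,
$$
\int|k(t,z;0,z')-m^{-1}g_t(x)|\,\mu(dz)\to0 .
$$
These integrals are uniformly bounded. Dominated convergence against $|f_0(z')|\,dz'$ proves statement 3.

Suppose now that $a$ is even in $v$. Duality gives $k^R(t,(x,v);0,(x',v'))=k^R(t,(x',-v');0,(x,-v))$. Hence $\mathcal A$ is symmetric in $L^2(e^{-\Psi}dy)$ for every $\Psi$. But
$$
\mathcal A=e^\Psi\operatorname{div}(e^{-\Psi}D^s\nabla\,\cdot\,)-\big((D-D^s)\nabla\Psi\big)\cdot\nabla .
$$
The first term is symmetric, and a nonzero real vector field never is. So $D=D^s$. $\square$

## 6. The Einstein relation

Write $F=e/R$ with $|e|=1$ and $R\ge1$. As in [LR], we use Girsanov's theorem up to time $R^2$. The density of $\mathbf P_z^F$ with respect to $\mathbf P_z$ on that interval has second moment at most $e^{\Lambda/2}$. So every functional $\Phi$ of the path on $[0,R^2]$ satisfies
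$$
\mathbf E_z^F|\Phi|\le C(\mathbf E_z\Phi^2)^{1/2}.\tag{25}
$$
By Girsanov's theorem and (3), the law of $Z_1$ under $\mathbf P^F_z$ is equivalent to Lebesgue measure for every $z$.

### 6.1. Ballistic motion in every medium

**Lemma 11.** *For $t\ge R^2$ and every bounded Borel set $A\subset\mathbb R^d$,*
$$
\mathbf P_z^F(X_t\in A)\le Ce^{C|v|^2/R^2}e^{-ct/R^2}\Big(R^{-d}\int_Ae^{F\cdot(y-x)}dy\Big)^{1/4}.\tag{26}
$$
*Moreover, $\liminf_{t\to\infty}e\cdot X_t/t\ge c/R$ holds $\mathbf P^F_z$-almost surely.*

*Proof.* Put $u(z')=\mathbf P^F_{z'}(X_{t-R^2}\in A)$. Since $0\le u\le1$, (25) bounds the left side of (26) by $C(\mathbf E_zu(Z_{R^2}))^{1/2}$. Next,
$$
\mathbf E_zu(Z_{R^2})\le\big\|e^{-F\cdot(x'-x)/2}k(R^2,z';0,z)\big\|_2\ \big\|e^{F\cdot(x'-x)/2}u(z')\big\|_2,
$$
with both norms taken in $z'$. Bound the first factor by (8), and the second by the adjoint of Lemma 5(b). This proves (26).

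Take $A=\{y:F\cdot(y-x)\le ct/R^2,\ |y-x|\le t^2\}$. Then (26) is summable over integer $t$. By (19), so is $\mathbf P^F_z(|X_t-x|>t^2)$. The Borel–Cantelli lemma gives the claim along integer times. Finally, (19) implies that $\sup_{n\le t\le n+1}|X_t-X_n|=o(n)$ almost surely. $\square$

### 6.2. Existence of the velocity

We compare an invariant measure with $\mathbb P$ on half-spaces. This idea comes from Rassoul-Agha's work on random walks [RA].

Let $\Omega$ be the set of media that satisfy (H) and the deterministic bounds on derivatives. It is compact in $C^\infty_{\rm loc}$. Let $\tau_x$ denote translation. The process $(\tau_{X_t}\omega,V_t)$ is a Feller Markov process on $\Omega\times\mathbb R^d$.

Start it with $\omega\sim\mathbb P$ and $Z_0=0$, and write $\mathrm{Pr}$ and $\mathrm E$ for the joint law of medium and path. By (19), the time averages of its laws are tight. Any limit point $\mathbb Q$ is invariant and has $\int|v|\,d\mathbb Q<\infty$.

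Let $\mathcal F_n$ be the σ-field generated by the medium in $\{e\cdot x\ge n\}$, and let $n_0=r_0+2$.

*Step 1: $\mathbb Q\ge c_F\,\mathbb P$ on $\mathcal F_{n_0}$, for some $c_F>0$.* Let $M_t=\max_{s\le t}e\cdot X_s$ and $E_t=\{e\cdot X_t=M_t\}$. Since $X$ is $C^1$, we have $M_t=\int_0^te\cdot V_s\,1_{E_s}\,ds$. By (19),
$$
\mathrm EM_t\le C\Big(t\int_0^t\mathrm{Pr}(E_s)\,ds\Big)^{1/2}.
$$
Lemma 11 and Fatou's lemma now give
$$
c_F:=\liminf_{t\to\infty}\frac1t\int_0^t\mathrm{Pr}(E_s)\,ds>0 .
$$

Let $\Phi\ge0$ be continuous and $\mathcal F_{n_0}$-measurable. Consider the event $E_t\cap\{n\le e\cdot X_t<n+1\}$. This event, and the value of $X_t$ on it, are determined by the driving noise and the medium in $\{e\cdot x\le n+1\}$. Given these data, $\Phi(\tau_{X_t}\omega)$ depends only on the medium in $\{e\cdot x\ge n+n_0\}$, which is independent of them. Summing over $n$ and using stationarity,
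$$
\mathrm E\,\Phi(\tau_{X_t}\omega)\ge\mathrm{Pr}(E_t)\,\mathbb E\Phi .
$$
Averaging in time and passing to the limit proves the claim.

*Step 2: the law of large numbers under $\mathbb Q$.* By Birkhoff's theorem, $X_t/t=t^{-1}\int_0^tV_s\,ds$ converges almost surely when the initial law is $\mathbb Q$. An invariant random variable of a stationary Markov process is almost surely a function of the initial state. So for $\mathbb Q$-almost every $(\omega,v)$, the limit under $\mathbf P^F_{(0,v)}$ is nonrandom. The laws of $Z_1$ from different starting points are equivalent, so the same limit holds from every starting point.

*Step 3: transfer to $\mathbb P$.* In the medium $\omega$, run two independent trajectories from independent standard Gaussian points of $\mathbb R^{2d}$. Let $\Gamma_n(\omega)$ be the probability that both stay in $\{e\cdot x>n\}$ forever, while their ratios $X_t/t$ fail to converge to a common limit.

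The function $\Gamma_n$ is $\mathcal F_n$-measurable. By Steps 1 and 2, $\Gamma_{n_0}=0$ holds $\mathbb P$-almost surely. Translates of a Gaussian measure are equivalent, so stationarity gives $\Gamma_n=0$ almost surely for every $n\in\mathbb Z$.

By Lemma 11, each trajectory stays in one of these half-spaces. Hence the two limits exist and coincide. Being independent, they equal a nonrandom vector $\ell(\omega)$. As in Step 2, this limit holds from every starting point. Thus $\ell(\omega)$ is translation invariant, and by ergodicity it is a constant $\ell(F)$. It is nonzero by Lemma 11.

### 6.3. The derivative at zero force

Fix $\eta\in(0,1)$. We will choose $K\ge1/\eta$ and then take $R\ge\max(K,r_0)$ large. Below, $C$ does not depend on $\eta$, $K$ or $R$.

Put $\Delta_n=(X_{(n+1)R^2}-X_{nR^2})/R$. By (20) and (25),
$$
\mathbf E_z^F|\Delta_0|^2\le C(1+|v|^2/R^2).\tag{27}
$$

*Good boxes.* Let $\zeta\in[0,1]$ be a continuous function of $\sup_{t\le R^2}|X_t-X_0|/R$, equal to $1$ on $[0,K-1]$ and to $0$ on $[K,\infty)$. Call a box $R(i+[0,1)^d)$, $i\in\mathbb Z^d$, *good* if for all $x$ in the box and all $|v|\le K$,
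$$
\mathbf E_z^F[1-\zeta]\le\eta^2,\qquad\big|\mathbf E_z^F[\zeta\Delta_0]-De\big|\le\eta.\tag{28}
$$
Otherwise call it *bad*. This property depends only on the medium within distance $KR$ of the box. For $x$ in a good box and $|v|\le K$, (27) and (28) give
$$
|\mathbf E_z^F\Delta_0-De|\le C\eta.\tag{29}
$$

Choose $K$ so large that Brownian motion with covariance $2D^s$ and drift $De$ satisfies the analogue of (28) strictly, for every unit vector $e$. We claim that the probability $q_F$ that a given box is bad tends to $0$ as $F\to0$.

It suffices to consider sequences $F\to0$ along which $e$ converges. Apply Proposition 10 with $\Psi_R(y)$ equal to $-e\cdot y$ times a fixed cutoff that equals $1$ on $[0,1]^d+B_{K+1}$. The expectations in (28) for the box at the origin only see the region where this potential produces the force $F$. They involve bounded continuous functionals of the path, and the proposition allows arbitrary convergent sequences of starting points. So almost surely this box is eventually good, which proves the claim.

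*Connected sets contain few bad boxes.* There are at most $C^n$ connected sets of $n$ boxes containing the box at the origin. If such a set contains at least $\eta n$ bad boxes, then it contains at least $\eta n/C_K$ bad boxes that are far enough apart to be independent. The probability that this happens for some such set is at most $(2C)^nq_F^{\eta n/C_K}$. For small $F$ this is summable in $n$.

By the Borel–Cantelli lemma, there is almost surely a finite $N_0(\omega)$ such that every such set, of any size $n$, contains at most $\eta n+N_0(\omega)$ bad boxes.

*The time spent in bad boxes.* Fix such a medium, for which Section 6.2 also applies, and start at $z=0$. The boxes containing $X_{nR^2}$, $0\le n<N$, lie in a connected set of at most $C\sum_{n<N}(1+|\Delta_n|)$ boxes. By (19) and (27), the expected number of distinct bad boxes among them is at most $C\eta N+N_0(\omega)$.

For a given box, consider the first $n$ at which $X_{nR^2}$ lies in the box and $|V_{nR^2}|\le K$. Apply the strong Markov property at that time, and then (26) with $A$ equal to the box. The expected number of later indices $n$ with $X_{nR^2}$ in the box is at most $C$. Consequently
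$$
\sum_{n<N}\mathbf P_0^F\big(X_{nR^2}\text{ is in a bad box},\ |V_{nR^2}|\le K\big)\le C\eta N+CN_0(\omega).\tag{30}
$$

*Conclusion.* Condition $\Delta_n$ on $Z_{nR^2}$, and distinguish three cases.

- If the box is good and $|V_{nR^2}|\le K$, use (29).
- If the box is bad and $|V_{nR^2}|\le K$, use (27) and (30).
- If $|V_{nR^2}|>K$, use (27) and the bound $\mathbf E_0^F[(1+|V_t|)1_{|V_t|>K}]\le C/K\le C\eta$, which follows from (19).

Summing over $n<N$ gives
$$
\limsup_{N\to\infty}\Big|\frac{\mathbf E_0^FX_{NR^2}}{NR}-De\Big|\le C\eta .
$$
By (19), $X_t/t$ is bounded in $L^2$, so $\mathbf E_0^FX_t/t\to\ell(F)$. Therefore $|\ell(F)-DF|\le C\eta|F|$ for all sufficiently small $F$. Since $\eta$ was arbitrary, Theorem 3 follows. $\square$
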